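\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{conj}[prop]{Conjecture}
\newtheorem{rema}[prop]{Remark}

\def\bA{{\mathbb A}}
\def\bC{{\mathbb C}}
\def\bP{{\mathbb P}}
\def\bQ{{\mathbb Q}}
\def\bR{{\mathbb R}}
\def\bZ{{\mathbb Z}}
\def\cD{{\mathcal D}}
\def\cF{{\mathcal F}}
\def\cG{{\mathcal G}}
\def\cO{{\mathcal O}}
\def\cR{{\mathcal R}}

\title{Manin's Conjecture for varieties with many rational points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Manin's Conjecture for every smooth projective variety $X\subset\bP^N$ of dimension $n$ over a number field whose $a$-invariant is at least $n-k$, provided that $n$ is large in terms of $k$ and the degree of the field. Nothing is assumed about the degree, the Picard rank or the equations of $X$. We also show that every other smooth variety of this dimension has a dense open subset with $O(B^{n-k})$ points of height at most $B$.
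\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X\subset\bP^N$ be a geometrically integral smooth projective variety of dimension $n$ over a number field $F$, and let $L$ be the hyperplane class. For $Q\subset X(F)$ write $N(Q,B)$ for the number of $x\in Q$ whose standard height $\prod_v\max_i\|x_i\|_v$ is at most $B$. According to \cite{FMT89} and \cite{BM90}, the growth of this function should be governed by
\[
a(X,L)=\min\{t\in\bR \mid K_X+tL \text{ is pseudo-effective}\}
\]
and by the dimension $b(F,X,L)$ of the face of the nef cone of curves on which $K_X+a(X,L)L$ vanishes. After the refinements of \cite{Pey95}, \cite{BT98} and \cite{Pey03}, the prediction reads as follows.

\begin{conj}[Manin's Conjecture]\label{conj}
Suppose that $X$ is geometrically rationally connected and that $X(F)$ is not thin. Then for some thin set $Z$,
\[
N(X(F)\setminus Z,B)\sim \mathsf c\,B^{a(X,L)}(\log B)^{b(F,X,L)-1},
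\]
where $\mathsf c$ is the constant of Peyre and Batyrev--Tschinkel.
\end{conj}

Lehmann, Sengupta and Tanimoto \cite{LST22} proved that subvarieties and covers with larger invariants contribute only a thin set. Their theorem leaves open the arithmetic question of whether a variety can have many rational points for no geometric reason. The known cases of Conjecture \ref{conj} all start from some special structure, such as a group action, explicit equations, or a degree that is small compared with the dimension. For arbitrary varieties the main result is the dimension growth theorem of Browning, Heath-Brown and Salberger (\cite{BHBS06}, \cite{Sal23}), which gives $N(X(F),B)\ll B^{n+\epsilon}$ for non-linear $X$ when $F=\bQ$.

One always has $a(X,L)\le n+1$. Our main theorem establishes the conjecture for all smooth varieties in the top range of exponents.

\begin{theo}\label{theo:main}
For all positive integers $k,g$ there is an integer $n_0$ with the following property. Let $X\subset\bP^N$ be a geometrically integral smooth projective variety of dimension $n\ge n_0$ over a number field $F$ of degree $g$.
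\begin{enumerate}
\item Suppose that $a(X,L)\ge n-k$. Then $b(F,X,L)=1$, the canonical map $\pi:X\to W$ of $K_X+a(X,L)L$ is a morphism, and for every sufficiently small dense open set $W^\circ\subset W$,
\[
N(\pi^{-1}(W^\circ)(F),B)=(\mathsf c+o(1))B^{a(X,L)},\qquad
\mathsf c=\sum_{w\in W^\circ(F)}\mathsf c(X_w)<\infty .
\]
Here $\mathsf c(X_w)$ is Peyre's constant of the fiber. We have $\mathsf c>0$ as soon as one of these fibers has an adelic point, and in particular if $X(F)$ is Zariski dense.
\item Suppose that $a(X,L)<n-k$. Then $N(U(F),B)=O(B^{n-k})$ for some dense open set $U\subset X$.
\end{enumerate}
\end{theo}

Thus in large dimension Conjecture \ref{conj} holds, with a closed exceptional set, whenever either the predicted count or the actual count on every dense open set grows faster than $B^{n-k}$.

\begin{rema}
We do not prove Conjecture \ref{conj} in general. Our $n_0$ is very large, and we make essential use of the fact that $L$ is very ample. (For divisors that are merely big the conjecture is false \cite{LT26}.) The set that we remove has the shape of the set $Z_0$ in \cite[Section 5]{LST22}. We do not compute the other parts of the exceptional set proposed there.
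\end{rema}

The closest earlier asymptotic formula is due to Browning and Heath-Brown \cite{BHB17}, who built on Birch \cite{Bir62}; it was extended to number fields in \cite{FM17}. It requires the dimension to be large in terms of the degree. In Theorem \ref{theo:main} the degree is unbounded and $X$ is usually not Fano. For example, the theorem applies to smooth hypersurfaces of bidegree $(e,d)$ in $\bP^1\times\bP^n$ with $n\ge n_0(d,g)$ and $e$ arbitrary, whereas the circle method of \cite{Sch16} needs both factors to be large in terms of both degrees. The base $W$ may even be of general type. Leading constants given by sums over fibers were obtained for certain conic bundles in \cite{FL19}.

\subsection{A summary of the proof}

The first step shows that a large number of points and a large $a$-invariant force the same geometry.

\begin{theo}\label{theo:structure}
For all $k,g$ there are constants $C,n_1$ with the following property. Let $X$ be as in Theorem \ref{theo:main}, of dimension $n\ge n_1$. Suppose that $a(X,L)\ge n-k$, or that no dense open set $U$ satisfies $N(U(F),B)=O(B^{n-k})$. Then $K_X+a(X,L)L$ is semiample and $b(F,X,L)=1$. The associated morphism $\pi:X\to W$ has $\dim W\le C$, and its general fiber is a smooth complete intersection in its linear span, of degree at most $C$ and index $a(X,L)$.
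\end{theo}

Each hypothesis implies that the linear sections of $X$ of a fixed dimension are covered by subvarieties of bounded degree and codimension. For the arithmetic hypothesis we iterate the determinant method \cite{HB02}, as in \cite{ELV23}. For the geometric one we use a quantitative form of the algebraicity criterion for foliations of \cite{Bos01}, \cite{BM16} and \cite{CP19}. We then extend these subvarieties to $X$ and contract the lines that they contain.

It remains to sum over the fibers. The equations of $X_w$ can have enormous coefficients compared with the size of the points being counted, so an estimate that depends polynomially on the coefficients, such as \cite{vI20}, is not enough. We cannot afford a factor $B^\epsilon$ either. The second step provides what is needed.

\begin{theo}\label{theo:uniform}
Fix $c\geq 0$ and $D\ge2$, and let $r$ be sufficiently large. Let $Y\subset\bA^r_\bQ$ be defined by $c$ forms of degrees $d_1,\dots,d_c\in[2,D]$ whose Jacobian matrix has rank $c$ on $Y$ outside a closed set of dimension at most $r-\sqrt r$. Then for all $P,T\ge1$, a cube of side $P$ inside $[-TP,TP]^r$ contains
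\[
O_{r,c,D}\big(TP^{\,r-d_1-\dots-d_c}\big)
\]
integer points of $Y$. The implied constant does not depend on $Y$.
\end{theo}

Cubes and boxes always have sides parallel to the axes. The proof compares $Y$ with a multilinear system, for which a normalized Gaussian count is almost monotone in $P$. This gains a very small power of the height of $Y$. The loss in the circle method is then made smaller still by repeated use of the Cauchy--Schwarz inequality.

In the last step we show that few fibers contain small points. Nothing is assumed about $W(F)$. We use only that the linear spans of two fibers have a small intersection.

\subsection{Structure of the paper}
Section \ref{sec:prelim} collects the counting results that we quote. Theorem \ref{theo:structure} is proved in Section \ref{sec:geom} and Theorem \ref{theo:uniform} in Section \ref{sec:uniform}; these two sections are independent. In Section \ref{sec:sum} we sum over the fibers and prove Theorem \ref{theo:main}.

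\section{Preliminaries}\label{sec:prelim}

Geometric arguments take place over $\bC$. The degree of a closed set is the sum of the degrees of its components. We write $e(z)=e^{2\pi iz}$, and $\|z\|$ for the distance from $z\in\bR$ to $\bZ$.

We will often use the following \emph{trivial bound}. If $Z\subset\bA^M$ is closed, of bounded degree and of codimension at least $b$, then a box with sides $P_1,\dots,P_M\ge1$ contains
\begin{equation}\label{eq:trivial}
O\big(P_1\cdots P_M/(\min_i P_i)^b\big)
\end{equation}
integer points of $Z$. For cubes this is the Schwartz--Zippel lemma, and a box can be cut into cubes. A point of $\bP^N(F)$ of height at most $B$ has coordinates in $\cO_F$ all of whose conjugates are $O(B^{1/g})$. Hence a subvariety of $\bP^N$ of dimension $s$ and bounded degree has $O(B^{s+1})$ such points.

A lattice with successive minima $\lambda_1\le\dots\le\lambda_s$ has a \emph{reduced basis} $b_1,\dots,b_s$, for which $|\sum x_ib_i|\asymp_s\max_i|x_i|\lambda_i$.

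\begin{theo}[{\cite{Bro04}, extending \cite{HB02}}]\label{theo:det}
Given $m,g$ and $\eta>0$ there is an integer $D$ with the following property. Let $[F:\bQ]=g$ and let $V\subset\bP^N_F$ be geometrically integral, with $1\le\dim V\le m$ and $\deg V>D$. Then the points of $V(F)$ of height at most $B$ lie on $O(B^\eta)$ hypersurfaces over $F$ of degree $O(1)$, none of which contains $V$. The implied constants depend only on $F,N,\eta$ and $\deg V$.
\end{theo}

\begin{theo}[{\cite{BHB17}, \cite{FM17}}]\label{theo:BHB}
Let $V\subset\bP^N_F$ be a geometrically integral smooth projective variety whose dimension is sufficiently large in terms of its degree. Then $V$ satisfies the Hasse principle and $N(V(F),B)=(\mathsf c(V)+o(1))B^{a(V,L)}$, where $\mathsf c(V)$ is Peyre's constant. This constant is positive if $V$ has an adelic point.
\end{theo}

\section{The geometry of varieties with many points}\label{sec:geom}

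\subsection{Linear sections}

\begin{defi}
Let $j,D$ be positive integers such that $m=2j+3<n$. We say that $X$ is \emph{$(j,D)$-covered} if, for a general linear subspace $\Lambda\subset\bP^N$ of codimension $n-m$, the subvarieties of $X\cap\Lambda$ of dimension at least $m-j$ and degree at most $D$ have dense union.
\end{defi}

The condition on $\Lambda$ is constructible. Thus there is a dense open set $\Omega$ of the Grassmannian on which $X\cap\Lambda$ is irreducible of dimension $m$ and the condition either always holds or always fails. We fix a linear projection $\phi:X\dashrightarrow\bP^{n-m}$ over $F$ with a general center. The center meets $X$ in codimension at least $2$, and the general fiber of $\phi$ has closure $X\cap\Lambda$ with $\Lambda\in\Omega$.

For the next two propositions put $j=2k+4$ and $m=2j+3$, and choose $D\ge2\cdot4^m$ as in Theorem \ref{theo:det} with $\eta=1/m$.

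\begin{prop}\label{prop:few}
If $X$ is not $(j,D)$-covered, then $N(U(F),B)=O(B^{n-k})$ for some dense open set $U$.
\end{prop}

\begin{proof}
Consider the subvarieties of dimension at least $m-j$ and degree at most $D$ that lie in the closure of a fiber of $\phi$. Their union is constructible and is not dense in a general fiber. So there is a dense open set $U$, defined over $F$, which avoids this union, the center of $\phi$, and the fibers that do not come from $\Omega$.

The points of $U(F)$ of height at most $B$ lie in $O(B^{n-m+1})$ fibers. In each fiber we repeat the following operation at most $m$ times. A geometrically integral component of degree greater than $D$ is replaced by its intersections with the hypersurfaces of Theorem \ref{theo:det}. A component that is not geometrically integral is replaced by the intersection of its geometric components. All degrees remain $O(1)$, and in the end our points lie on $O(B)$ geometrically integral subvarieties of degree at most $D$. Those that meet $U$ have dimension less than $m-j$, so each has $O(B^{m-j})$ points. The total is $O(B^{n-j+2})$.
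\end{proof}

\begin{prop}\label{prop:largea}
If $a(X,L)\ge n-k$, then $X$ is $(j,D)$-covered.
\end{prop}

\begin{proof}
Choose a nef curve class $\alpha$ with $L\cdot\alpha=1$ and $-K_X\cdot\alpha=a(X,L)$. We compute degrees and slopes of sheaves against $\alpha$. By \cite{GKP16}, Harder--Narasimhan filtrations exist in this setting, and maximal and minimal slopes are additive under reflexive tensor products.

There is an extension $0\to\cO_X\to\mathcal E\to T_X\to0$ with $\mathcal E\subset\cO_X(L)^{N+1}$. Hence a subsheaf of $T_X$ of rank $f$ has degree at most $f+1$. Let $\cG\subset T_X$ be the foliation of rank $m$ defined by $\phi$. Since $T_X/\cG$ embeds in $\phi^*T_{\bP^{n-m}}$ outside codimension $2$, we have
\[
\deg\cG\ge a(X,L)-(n-m+1)\ge m-k-1 .
\]
Let $\cF\subset\cG$ be the largest term of the Harder--Narasimhan filtration all of whose slopes are at least $1/2$, and let $f$ be its rank. Then $m-k-1\le f+1+(m-f)/2$, so $f\ge m-j$. The bracket $\wedge^2\cF\to\cG/\cF$ vanishes for slope reasons, so $\cF$ is a foliation.

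Let $Y$ be the Zariski closure of the leaf through a very general point and let $h(t)$ be its Hilbert function. We work on the open set where $\cF$ is a subbundle, whose complement has codimension at least $2$. The forms of degree $t$ generate a subsheaf $\mathcal V$ of the bundle of jets of $\cO_X(tL)$ along the leaves. If the order of the jets is large, then $\mathcal V$ has rank $h(t)$. It has non-negative degree because it is globally generated. Filter $\mathcal V$ by order of vanishing. The $i$-th graded piece is a subsheaf of $\operatorname{Sym}^i\cF^\vee\otimes\cO_X(tL)$, so it has rank $r_i\le\binom{i+f-1}{i}$ and degree at most $r_i(t-i/2)$. Therefore $\sum ir_i\le2t\,h(t)$, which gives
\[
h(t)\le2\sum_{i\le4t}r_i\le2\binom{4t+f}{f}.
\]
So $Y$ has dimension $f$ and degree at most $2\cdot4^m$. It lies in the closure of a fiber of $\phi$, and the assertion follows.
\end{proof}

\subsection{Extending subvarieties}

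Let $V\subset\bP^N$ be a projective variety and let $D\ge1$. Consider the rational functions on $V$ that are constant on the general member of every covering family of irreducible curves of degree at most $D$. They form an algebraically closed subfield of $\bC(V)$ in the relative sense, so they define a rational map with irreducible general fibers. We call the closures of these fibers the \emph{$D$-leaves} of $V$. The next lemma is a form of the product argument of Campana and Nadel (see \cite{Nad91}, \cite{EKL95}).

\begin{lemm}\label{lemm:leaves}
Suppose that $\dim V\le m$.
\begin{enumerate}
\item A subvariety of degree at most $D$ through a very general point of $V$ lies in the $D$-leaf through that point.
\item A general $D$-leaf has degree at most $(mD)^m$.
\end{enumerate}
\end{lemm}

\begin{proof}
For (1), apply the definition to the general curve sections of the subvariety.

For (2), start from the diagonal $Z_0$ and construct irreducible subvarieties $Z_0\subsetneq\dots\subsetneq Z_s\subset V\times V$ such that $Z_{i+1}$ is swept out by curves $\{x\}\times C$, with $\deg C\le D$, through general points of $Z_i$. We stop when no enlargement is possible, so $s\le m$. The fiber of $Z_s$ over a point $y$ of the second factor is then constant as $y$ moves along a general member of any of our covering families. So this fiber depends only on the leaf through $y$. It contains $y$, and hence it contains the whole leaf. Restricting to a general leaf $Y$, we get a chain of the same kind from the diagonal of $Y$ to $Y\times Y$.

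Suppose that $\deg Y>(mD)^m$. For large $t$ there is then a family of divisors in $|tL|$ on a resolution of $Y$, parametrized by an affine open set of the first factor, with multiplicity greater than $mDt$ along the diagonal. Let $\nu_i$ be its multiplicity along $Z_i$. Differentiation in the parameter \cite[Proposition 2.3]{EKL95} gives another such family which has multiplicity at least $\nu_i-\nu_{i+1}$ along $Z_i$ and does not contain $Z_{i+1}$. Intersecting with $\{x\}\times C$ gives $\nu_i-\nu_{i+1}\le Dt$. Since $\nu_s=0$, this is a contradiction.
\end{proof}

\begin{prop}\label{prop:lines}
For all $j,D$ there is a constant $C$ such that every $(j,D)$-covered smooth variety $X$ of dimension $n\ge C$ has a covering family of lines $\ell$ with $-K_X\cdot\ell\ge n-C$.
\end{prop}

\begin{proof}
Put $D_0=D$ and $D_{i+1}=(mD_i)^m$. Let $j_i$ be the codimension of the $D_i$-leaves of a very general linear section of $X$ of dimension $m-i$. Lemma \ref{lemm:leaves} gives $j_0\le j$. Applied to hyperplane sections of leaves, it also gives $j_{i+1}\le j_i$. Hence $j_i=j_{i+1}$ for some $i\le j$. Call this common value $e$. The $D_i$-leaves have dimension $m-i-e\ge3$.

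Let $I$ be the variety of triples $(\Lambda,x,y)$, where $\Lambda$ is a linear space of codimension $n-m+i$ and $x\ne y$ are points of $X\cap\Lambda$. Let $\cR\subset I$ be the closure of the set of triples with $(\Lambda,x)$ very general and $y$ in the $D_i$-leaf through $x$. The leaves are canonically defined, so they descend to the function field of the Grassmannian. Thus $\cR$ is irreducible of codimension $e$. Define $\cR'\subset I'$ in the same way, using linear spaces of one dimension less and $D_{i+1}$-leaves.

The variety of quadruples $(\Lambda'\subset\Lambda,x,y)$ is a projective bundle over both $I$ and $I'$. The preimages of $\cR$ and $\cR'$ are irreducible of codimension $e$. We claim that they coincide. Indeed, let $Y$ be the leaf through $x$ in $X\cap\Lambda$ and let $\Lambda'\subset\Lambda$ be a very general hyperplane through $x$. Since $\dim Y\ge3$, the section $Y\cap\Lambda'$ is irreducible by Bertini's theorem. It has degree at most $D_{i+1}$, so it lies in a $D_{i+1}$-leaf. Thus the first preimage is contained in the second, which proves the claim.

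Two spaces $\Lambda$ through $x$ and $y$ can be joined by a chain in which consecutive members share a hyperplane through $x$ and $y$. By the claim, whether $(\Lambda,x,y)$ lies in $\cR$ does not depend on $\Lambda$. So $\cR$ is the preimage of a closed set of codimension $e$ in the complement of the diagonal of $X\times X$. Let $G_x$ be the closure of the fiber of this set over a very general $x$. It has pure dimension $n-e$, and its section by a very general $\Lambda\ni x$ is the leaf through $x$. By Bertini's theorem $G_x$ is irreducible of degree at most $D_{j+1}$.

Project $G_x$ finitely and birationally onto a hypersurface of degree $\delta=\deg G_x$. The lines on this hypersurface through a given point are defined by $\delta$ equations in $\bP^{n-e}$. If the projection is an isomorphism over that point, these lines lift to lines on $G_x$. So the lines on $X$ through a very general point form a family of dimension at least $n-j-D_{j+1}$. Such lines are free \cite[II.3.11]{Kol96}, so this family has dimension $-K_X\cdot\ell-2$ at $\ell$. We may take $C=j+D_{j+1}$.
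\end{proof}

\subsection{The canonical map}

The contraction argument below goes back to \cite{BSW92}.

\begin{proof}[Proof of Theorem \ref{theo:structure}]
By Propositions \ref{prop:few}, \ref{prop:largea} and \ref{prop:lines}, there is an irreducible covering family of lines with $\iota=-K_X\cdot\ell\ge n-C$, where $C$ depends only on $k,g$. The members through any point $z\in X$ sweep out a cone of dimension at least $\iota-1$. All curves in this cone are numerically proportional to $\ell$ by \cite[II.4.21]{Kol96}.

Let $\tau\ge\iota$ be the least number such that $K_X+\tau L$ is nef. By the cone theorem, the curves on which this divisor vanishes span finitely many extremal rays. Each such ray has length at least $\tau$, so its contraction has a fiber of dimension at least $\tau-1$ by \cite{Wis91}. Take $z$ in this fiber. The fiber meets the cone of lines through $z$ in dimension at least $2\iota-2-n$, which is positive for large $n$. Hence the ray is spanned by $\ell$. It follows that $\tau=\iota=a(X,L)$ and that $b(F,X,L)=1$. The divisor $K_X+\iota L$ is semiample by the basepoint-free theorem.

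A general fiber $X_w$ of the resulting morphism is smooth, satisfies $-K_{X_w}=\iota L$, and has dimension at least $\iota-1$. In particular $\dim W\le C+1$. If $\dim X_w=\iota-1$, then $X_w$ is a linear space by the Kobayashi--Ochiai theorem. Otherwise its section by $\iota-1$ general hyperplanes is an anticanonically embedded smooth Fano variety of dimension at most $C+1$. By \cite{KMM92} the degree of $X_w$ is therefore bounded in terms of $C$, and so is the codimension of $X_w$ in its span. A smooth variety of degree $\delta$ and codimension $c\geq 1$ in $\bP^s$ is a complete intersection if $2c\delta\le s$ \cite[Corollary 3]{BEL91}. This applies to $X_w$ for large $n$, and it only remains to enlarge $C$.
\end{proof}

\section{A uniform bound for complete intersections}\label{sec:uniform}

Put $\Delta_hG(x)=G(x+h)-G(x)$. A form $G$ of degree $d$ has the symmetric multilinear form $\Phi_G(h_1,\dots,h_d)=\Delta_{h_1}\cdots\Delta_{h_d}G$. For a set of indices $I$ we write $h_I=(h_t)_{t\in I}$ and $\Delta_{h_I}=\prod_{t\in I}\Delta_{h_t}$.

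The \emph{rank} of a form is the codimension of $\{\nabla G=0\}$. The rank of a system is the least rank of a non-trivial complex linear combination of members of the same degree. Restricting a form to a linear subspace cannot increase its rank, because a cone of codimension $b$ meets a linear subspace in codimension at most $b$.

\begin{lemm}\label{lemm:degenerate}
Let $G_1,\dots,G_c$ be a system of forms of degrees $d_s\ge2$ and of rank at least $\rho$. For $h=(h_1,\dots,h_j)$ consider the linear forms $\Phi_{G_s}(h_I,\cdot)$ with $|I|=d_s-1$, and let $m$ be their number. The set of $h$ for which they are linearly dependent has codimension at least $\rho-m$.
\end{lemm}

\begin{proof}
It suffices to show that a fixed non-trivial relation $\sum\lambda_{s,I}\Phi_{G_s}(h_I,\cdot)=0$ holds in codimension at least $\rho$. Let $d$ be the largest degree $d_s$ that occurs, and let $I$ be an index set that occurs with it. Keeping only the terms of degree $d-1$ in $h$ cannot decrease the dimension of the solution set, and it gives a cone. Intersect this cone with the subspace where $h_t=x$ for $t\in I$ and $h_t=0$ otherwise. The result is $\{\nabla G(x)=0\}$, where $G=\sum_{d_s=d}\lambda_{s,I}G_s$.
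\end{proof}

\subsection{A bound depending on the coefficients}

The next lemma follows the method of \cite{Bir62} and \cite{BHB17}. We give the proof because we need the exponent of $H$ to be polynomial in the number of equations, and we cannot lose a logarithm.

\begin{lemm}\label{lemm:crude}
Put $C=D^D(m+2)^2$. Let $G_1,\dots,G_m$ be forms in $M$ variables, of degrees $d_i\in[2,D]$, with integer coefficients of size at most $H$. If the system has rank at least $m+2^{D+1}C$, then for $P\geq 1$ it has $O_{M,m,D}(H^CP^{M-\sum d_i})$ integer zeros in $[-P,P]^M$.
\end{lemm}

\begin{proof}
Let $S(\alpha)=P^{-M}\sum_x e(\sum\alpha_iG_i(x))$, where $x$ runs over the integer points of the cube. Suppose that $|S(\alpha)|\ge\epsilon$ with $0<\epsilon\le1$. For a large constant $A$ put
\[
K=A\epsilon^{-1/(2C)},\qquad T=AHK,\qquad Q_{D+1}=1,\qquad Q_d=(T^{m+2}Q_{d+1})^D .
\]
We prove by descending induction on $d$ that
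\begin{equation}\label{eq:major}
\text{some $1\le q\le Q_d$ satisfies $\|q\alpha_i\|\le Q_dP^{-d_i}$ whenever $d_i\ge d$.}
\end{equation}

Let $q\le Q=Q_{d+1}$ be given by the previous step, and put $P'=P/(TQ)$. We may assume that some $G_i$ has degree $d$. We may also assume that $P'\ge K$, since otherwise $P^D\le Q_d$ and \eqref{eq:major} is trivial. Split the cube into $O((P/P')^M)$ sets $x_0+q\mathcal B$, where $\mathcal B$ is a box with sides at most $P'$. On each of them the phase $\sum_{d_i>d}\alpha_iG_i(x_0+qy)$ agrees modulo $1$ with a function of $y$ whose derivatives of order $u\ge1$ are $O(P'^{-u})$. We remove it by partial summation. This gives such a box $\mathcal B$ and a polynomial $f$ of degree at most $d$, with degree $d$ part $q^d\sum_{d_i=d}\alpha_iG_i$, such that
\[
\Big|\sum_{y\in\mathcal B}e(f(y))\Big|\gg\epsilon P'^M .
\]

For $h=(h_1,\dots,h_{d-1})$ put $\theta_t(h)=q^d\sum_{d_i=d}\alpha_i\Phi_{G_i}(h,\mathbf e_t)$, where $\mathbf e_1,\dots,\mathbf e_M$ is the standard basis. We apply Weyl differencing $d-1$ times and then the Cauchy--Schwarz inequality once more, obtaining
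\[
\epsilon^{2^d}\ll P'^{-M(d-1)}\sum_{|h|_\infty\le P'}\ \prod_{t=1}^M(1+P'\|\theta_t(h)\|)^{-2}.
\]
The map $\theta$ is linear in $h_{d-1}$. So the number of $h$ for which $\theta(h)$ lies in a given cube of side $1/P'$ modulo $1$ is at most the number of $|h|_\infty\le2P'$ with all $\|\theta_t(h)\|\le1/P'$. The weights above are summable over these cubes, so the latter $h$ have density $\gg\epsilon^{2^D}$. By Davenport's shrinking lemma \cite[Lemma 2.3]{Bir62}, applied to each $h_u$ in turn, a proportion $\gg\epsilon^{2^D}$ of the $h$ with $|h|_\infty\le K$ satisfy
\[
\|\theta_t(h)\|\ll K^{d-1}P'^{-d}\qquad(1\le t\le M).
\]
None of these implied constants depends on $A$.

By Lemma \ref{lemm:degenerate} and \eqref{eq:trivial}, the forms $\Phi_{G_i}(h,\cdot)$ with $d_i=d$ are dependent for a proportion $O(K^{-2^{D+1}C})=O(A^{-1}\epsilon^{2^D})$ of all $h$ in this range. For large $A$, one of our $h$ therefore gives a non-zero maximal minor $\delta$ of the matrix $(\Phi_{G_i}(h,\mathbf e_t))$. We have $|\delta|\le T^{Dm}$, and Cramer's rule gives $\|\delta q^d\alpha_i\|\le T^{Dm}P'^{-d}$ for $d_i=d$. So $|\delta|q^d$ satisfies \eqref{eq:major}.

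Since $Q_2^{m+1}\le T^C$, the case $d=2$ shows that $\{|S|\ge\epsilon\}\subset[0,1]^m$ has measure $O(H^C\epsilon^{-1/2}P^{-\sum d_i})$. Integrating over $\epsilon$ gives $\int|S|\ll H^CP^{-\sum d_i}$, as required.
\end{proof}

\subsection{Multilinear systems}

For the rest of this section $Y$ is as in Theorem \ref{theo:uniform}, and implied constants depend only on $r,c,D$. We may assume that $c\ge1$ and $P\ge2$. The scheme $Y$ is a generically smooth complete intersection, hence reduced. Let $H\ge2$ be least such that its ideal has homogeneous generators $f_1,\dots,f_c$, of degrees $d_1,\dots,d_c$, with integer coefficients of size at most $H$. If $G$ is a non-trivial combination of the $f_s$ of one degree, then the cone $\{\nabla G=0\}$ meets $Y$ only in singular points. So the system $f_1,\dots,f_c$ has rank at least $\rho=\sqrt r-c$.

Put $J=\lceil(\log r)^2\rceil$. For $0\le j\le J$ let $\cD_j\subset(\bA^r)^j$ be defined by
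\[
\Phi_{f_s}(h_I)=0\qquad(1\le s\le c,\ I\subset\{1,\dots,j\},\ |I|=d_s).
\]
Let $m_j$ be the number of these equations that involve a given $h_i$, and put $e_j=jm_j=\sum_sd_s\binom j{d_s}$. These numbers are bounded by powers of $\log r$, so they are negligible compared with $\rho$. For $Z\subset\cD_j$ define
\[
\mu(Z;P_1,\dots,P_j)=\prod_{i=1}^jP_i^{m_j-r}\sum_{h\in Z\cap\bZ^{rj}}\exp\Big(-\pi\sum_{i=1}^j\frac{|h_i|^2}{P_i^2}\Big),
\]
and write $\mu_j(P)=\mu(\cD_j;P,\dots,P)$. If $Z$ is closed, of bounded degree and of codimension greater than $2e_j$ in $(\bA^r)^j$, then \eqref{eq:trivial} gives
\begin{equation}\label{eq:small}
\mu(Z;P_1,\dots,P_j)\ll1/K\qquad\text{for }K\le P_1,\dots,P_j\le K^2 .
\end{equation}

Call $h$ \emph{$i$-degenerate} if the $m_j$ equations involving $h_i$ are dependent as linear forms in $h_i$. This condition does not involve $h_i$. By Lemma \ref{lemm:degenerate} it holds in codimension at least $\rho-m_j$, so \eqref{eq:small} applies to it.

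\begin{lemm}\label{lemm:monotone}
For $P\ge K\ge2$ we have $\mu_j(P)\le\mu_j(K)+O(1/K)$. Moreover $\mu(\cD_j;P_1,\dots,P_j)\ll1$ whenever $K\le P_1,\dots,P_j\le K^2$.
\end{lemm}

\begin{proof}
For a lattice $\Gamma$ of rank $s$ put $\vartheta_\Gamma(P)=\sum_{x\in\Gamma}\exp(-\pi|x|^2/P^2)$. Poisson summation gives $P^{-s}\vartheta_\Gamma(P)=\vartheta_{\Gamma^*}(1/P)/\det\Gamma$, which is non-increasing in $P$. If $h$ is not $i$-degenerate and its other entries are fixed, then $h_i$ ranges over a lattice of rank $r-m_j$. So lowering $P_i$ does not decrease the contribution of these $h$. We lower $P_1,\dots,P_j$ to $K$ in turn and use \eqref{eq:small} for the degenerate points. This gives
\[
\mu(\cD_j;P_1,\dots,P_j)\le\mu_j(K)+O(1/K)\qquad\text{for }K\le P_1,\dots,P_j\le K^2.
\]
Applying this at the scales $K,K^2,K^4,\dots$ proves the first assertion. The second follows because $\mu_j(2)\ll1$.
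\end{proof}

We next show that $\mu$ cannot concentrate on a proper closed subset. Write $\cD=\cD_D$.

\begin{lemm}\label{lemm:dense}
If $Z\subsetneq\cD$ is closed and of bounded degree, then $\mu(Z;K^2,\dots,K^2)\ll1/K$ for $K\ge2$.
\end{lemm}

\begin{proof}
We use induction on $\dim Z$. We may assume that $Z$ is irreducible and, by \eqref{eq:small}, that it has codimension at most $2e_D$ in $(\bA^r)^D$. For $h\in\cD$ let $L_i(h)\subset\cD$ be the linear space obtained by varying $h_i$. Let $Z_i$ be the set of $h\in Z$ that are $i$-degenerate or satisfy $L_i(h)\subset Z$. This set is closed, and it has bounded degree by elimination theory.

Take an integer point $h\in Z\setminus Z_i$. The integer points of $L_i(h)$ form a lattice $\Gamma$ of rank $s=r-m_D$, with successive minima $\lambda_t$, and $Z\cap L_i(h)$ is a proper closed subset. By \eqref{eq:trivial} in a reduced basis, for $u\geq 1$ this subset has
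\[
\ll\prod_{t<s}(1+uK^2/\lambda_t)\ll(uK)^{s-1}\vartheta_\Gamma(K)
\]
points of $\Gamma$ of length at most $uK^2$. It follows from Lemma \ref{lemm:monotone} that
\[
\mu(Z\setminus Z_i;K^2,\dots,K^2)\ll K^{-1}\mu(\cD;K^2,\dots,K,\dots,K^2)\ll1/K ,
\]
with $K$ in the $i$-th place. If $Z_i\ne Z$ for some $i$, we are done by induction.

Suppose that $Z_i=Z$ for all $i$. Let $Z'$ be any component of $\cD$. Consider the triples $(h,y,h')\in Z\times(\bA^r)^D\times Z'$ for which all the points
\[
p_i=(y_1,\dots,y_i,h_{i+1},\dots,h_D),\qquad p'_i=(y_1,\dots,y_i,h'_{i+1},\dots,h'_D)\qquad(0\le i\le D)
\]
lie in $\cD$. They include $Z\times\{0\}\times Z'$, so some component of this set surjects onto $Z\times Z'$. That component has codimension at most $(2D+3)e_D<\rho-m_D$ in $(\bA^r)^{3D}$. At its general point, therefore, none of the $p_i$ or $p'_i$ is degenerate. Consecutive members of the sequence $h=p_0,\dots,p_D=p'_D,\dots,p'_0=h'$ differ in a single entry, so they all lie in $Z$. Thus $Z'\subset Z$ for every $Z'$, contradicting $Z\ne\cD$.
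\end{proof}

\begin{lemm}\label{lemm:gain}
With $\gamma=1/(4Dr^D)$ we have $\mu_D(P)\ll\min(H,P)^{-\gamma}$.
\end{lemm}

\begin{proof}
Put $K=\min(H,P)^\gamma$. By Lemma \ref{lemm:monotone} we may assume that $K$ is large. A form $G$ of degree $d\le D$ lies in the ideal of $Y$ if and only if $\Phi_G(h_1,\dots,h_d)$ vanishes on $\cD$. One implication is the Leibniz rule. The other holds because $(y,\dots,y)\in\cD$ for $y\in Y$ and $Y$ is reduced.

Let $\Sigma$ be the set of integer points of $\cD$ of length at most $K^3$. Suppose that every such $\Phi_G$ that vanishes on $\Sigma$ vanishes on $\cD$. Then the degree $d$ part of the ideal is the solution space of linear equations in at most $r^D$ unknowns with integer coefficients $O(K^{3D})$. By Cramer's rule it has a basis with integer coefficients $O(K^{3Dr^D})$. We can extract a minimal set of generators from these bases, contradicting $H\ge K^{4Dr^D}$.

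So $\Sigma$ lies in a proper closed subset of $\cD$ of bounded degree. It contributes $O(1/K)$ to $\mu_D(K^2)$ by Lemma \ref{lemm:dense}, and so do the points outside $\Sigma$, by the decay of the Gaussian. Since $K^2\le P$, Lemma \ref{lemm:monotone} gives $\mu_D(P)\ll1/K$.
\end{proof}

\subsection{Counting parallelepipeds}

\begin{proof}[Proof of Theorem \ref{theo:uniform}]
Let $S$ be the set of integer points of $Y$ in the given cube. Let $N_j$ be the number of $(x,h_1,\dots,h_j)$ such that $x+\sum_{t\in I}h_t\in S$ for every $I\subset\{1,\dots,j\}$. These tuples satisfy
\begin{equation}\label{eq:cubes}
\Delta_{h_I}f_s(x)=0\qquad(1\le s\le c,\ |I|\le d_s),
\end{equation}
and in particular $h\in\cD_j$. The degrees of the forms \eqref{eq:cubes} add up to $E_j=\sum_sd_s\sum_{t\le d_s}\binom jt$, and $E_{j+1}=2E_j-e_j$. Put $R_j=N_jP^{E_j-r(j+1)}$. We must prove that $R_0\ll T$.

If $\nu(h)$ is the number of admissible $x$ for a given $h$, then $N_j=\sum\nu(h)$ and $N_{j+1}=\sum\nu(h)^2$. There are $O(\mu_j(P)P^{rj-e_j})$ values of $h$ with $\nu(h)\ne0$. The Cauchy--Schwarz inequality gives $R_j^2\ll\mu_j(P)R_{j+1}$. We use Lemma \ref{lemm:gain} for $j=D$ and Lemma \ref{lemm:monotone} for the other $j<J$, and obtain
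\begin{equation}\label{eq:chain}
R_0\ll R_J^{2^{-J}}\min(H,P)^{-\gamma2^{-D-1}}.
\end{equation}

We claim that the system \eqref{eq:cubes} has rank at least $\rho$. On the subspace $h_t=u_tx$ a combination $\sum_{d_s=d}\sum_I\lambda_{s,I}\Delta_{h_I}f_s$ becomes $\sum_s(\sum_I\lambda_{s,I}p_I(u))f_s(x)$. Here $p_I$ is the sum of the terms of $(1+\sum u_t)^d$ that involve exactly the variables in $I$. The $p_I$ with $|I|\le d$ are linearly independent. So for general $u$ a non-trivial combination restricts to a non-trivial combination of the $f_s$, which proves the claim.

For $j=J$ the system has $m\le c(J+1)^D$ members, with coefficients $O(H)$. The number $C=D^D(m+2)^2$ is bounded by a power of $\log r$, so Lemma \ref{lemm:crude} applies in $[-TP,TP]^{r(J+1)}$. It gives $R_J\ll H^CT^{r(J+1)}$. Trivially $R_J\ll P^{E_J}$ as well. Hence
\[
R_J\ll T^{r(J+1)}\min(H,P)^{C+E_J}.
\]
Since $2^J$ grows faster than any power of $r$, for large $r$ we have $r(J+1)\le2^J$ and $(C+E_J)2^{-J}\le\gamma2^{-D-1}$. Now \eqref{eq:chain} gives $R_0\ll T$.
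\end{proof}

\section{Summing over the fibers}\label{sec:sum}

We first bound the number of members of a family of nearly disjoint subspaces that contain short vectors. The point is that the exponent grows only logarithmically with the dimension of the subspaces and does not depend on the degree of the family.

\begin{lemm}\label{lemm:subspaces}
Let $S$ be a variety of dimension $\kappa$ over $\bQ$, with a morphism $w\mapsto E_w$ to the Grassmannian of $r$-dimensional subspaces of $\bQ^M$. Suppose that $\dim(E_w\cap E_{w'})\le u$ for distinct $w,w'\in S(\bQ)$. For $R\ge1$ let $V_w(R)$ be the span of the integer vectors in $E_w$ of length at most $R$. As $w$ ranges over $S(\bQ)$, there are $O(R^A)$ distinct spaces $V_w(R)$, where
\[
A=9u^2+18\kappa\log(2r).
\]
\end{lemm}

\begin{proof}
Let $\Lambda\subset\bQ^M$ be any subspace. Consider the $w$ for which $V_w(R)\subset\Lambda$ and $E_w\cap\Lambda$ has a given dimension $r'\geq 1$. The spaces $E_w\cap\Lambda$ lie in a semialgebraic subset of a real Grassmannian, of dimension at most $\kappa$ and of complexity bounded independently of $\Lambda$. By \cite[Chapter 5]{YC04} this subset is covered by $O(\delta^{-\kappa})$ balls of radius $\delta$, uniformly in $\Lambda$.

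The vectors of length at most $R$ that come from one ball lie within $O(\delta R)$ of a fixed real subspace of dimension $r'$. The exterior product of $s\ge3r'/2$ of them has length $O(R^s\delta^{s/3})$. If $\delta$ is a small constant multiple of $R^{-3}$ and the vectors are integral, this product vanishes. So the spaces $V_w(R)$ under consideration lie in $O(R^{3\kappa})$ subspaces of dimension less than $3r'/2$.

Apply this first to $\Lambda=\bQ^M$ and $r'=r$, and then repeatedly to the subspaces obtained. For a given $\Lambda$ at most one $w$ has $r'>(\dim\Lambda+u)/2$, and we set this $w$ aside. The new subspaces $\Lambda'$ then satisfy
\[
\dim\Lambda'-3u<\tfrac34(\dim\Lambda-3u).
\]
After at most $6\log(2r)$ rounds all our subspaces have dimension at most $3u$. Their number, and the number of $w$ set aside, is $O(R^{18\kappa\log(2r)})$. Each of them contains $O(R^{3u})$ integer vectors of length at most $R$, and these span $O(R^{9u^2})$ different subspaces.
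\end{proof}

\begin{theo}\label{theo:fibration}
For all $C,g$ there is an integer $n_2$ with the following property. Let $X\subset\bP^N$ be a geometrically integral projective variety of dimension $n\ge n_2$ over a number field $F$ of degree $g$. Let $\pi:X\to W$ be a surjective morphism with $\dim W\le C$ whose general fiber is a smooth complete intersection in its span, of degree at most $C$ and index $a$. Then for every sufficiently small dense open set $W^\circ\subset W$,
\[
\lim_{B\to\infty}B^{-a}N(\pi^{-1}(W^\circ)(F),B)=\sum_{w\in W^\circ(F)}\mathsf c(X_w)<\infty .
\]
\end{theo}

\begin{proof}
Choose $W^\circ$ smooth and so small that the spans $\bP(E_w)$ of the fibers form a projective bundle and every fiber is a smooth complete intersection of the same multidegree $(d_1,\dots,d_c)$ in its span, with all $d_s\ge2$. Then $a=\dim_FE_w-\sum d_s$. The numbers $c$, $d_s$ and $|n-a|$ are bounded in terms of $C$.

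If $w\ne w'$, then $\dim_F(E_w\cap E_{w'})\le2c$. Otherwise the $2c$ equations of the two fibers would have a common zero in $\bP(E_w\cap E_{w'})$, whereas the fibers are disjoint.

Identify $\cO_F^{N+1}$ with $\bZ^M$, and regard $E_w$, for $w\in W^\circ(F)$, as a subspace of $\bQ^M$ of dimension $r=g\dim_FE_w$. Lemma \ref{lemm:subspaces} applies to the Weil restriction of $W^\circ$ with $u=2cg$, and its exponent satisfies $A=O_{C,g}(\log n)$. For large $n$ we therefore have
\begin{equation}\label{eq:room}
ga>A+u+1.
\end{equation}
Let $\lambda(w)$ be the $(u+1)$-st successive minimum of the lattice $E_w\cap\bZ^M$. If $\lambda(w)\le R$, then $\dim V_w(R)>u$, so $V_w(R)$ determines $w$. Hence
\begin{equation}\label{eq:count}
\#\{w\in W^\circ(F)\mid\lambda(w)\le R\}\ll R^A .
\end{equation}

Every point of height at most $B$ is represented by a vector in $\bZ^M$ of length at most $R$, where $R$ is a constant multiple of $B^{1/g}$. For the fibers with $\lambda(w)>R$ these vectors lie in $O(R^A)$ spaces of dimension at most $u$. By \eqref{eq:room} those fibers contribute $O(R^{A+u})=o(B^a)$ points in total.

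Now suppose that $\lambda=\lambda(w)\le R$. Use a reduced basis of $E_w\cap\bZ^M$ to view the Weil restriction of the affine cone over $X_w$ as a subvariety $Y\subset\bA^r_\bQ$. Over $\bC$ it is a product of $g$ cones over smooth complete intersections. So it is defined by $gc$ forms, and its singular locus has dimension at most $r-r/g\le r-\sqrt r$. Thus Theorem \ref{theo:uniform} applies, with exponent $r-g\sum d_s=ga$. A vector of length at most $R$ has its first $u$ coordinates $O(R)$ and its other coordinates $O(R/\lambda)$. We cover this box by $O(\lambda^u)$ cubes of side $P=R/\lambda$ and take $T\ll\lambda$. This gives
\[
N(X_w(F),B)\ll\lambda^{u+1}(R/\lambda)^{ga}\ll\lambda(w)^{u+1-ga}B^a,
\]
uniformly in $w$ and $B$. By \eqref{eq:room} and \eqref{eq:count} the series $\sum_w\lambda(w)^{u+1-ga}$ converges. For each fixed $w$, Theorem \ref{theo:BHB} gives $B^{-a}N(X_w(F),B)\to\mathsf c(X_w)$. The theorem follows by dominated convergence.
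\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
Take $C$ and $n_1$ from Theorem \ref{theo:structure} and $n_2$ from Theorem \ref{theo:fibration}, and put $n_0=\max(n_1,n_2)$. If $a(X,L)\ge n-k$, these two theorems give the formula in (1). The statement about positivity follows from Theorem \ref{theo:BHB}.

Suppose that $a(X,L)<n-k$ and that (2) fails. Then Theorem \ref{theo:structure} applies again, and Theorem \ref{theo:fibration} provides a dense open set with $O(B^{a(X,L)})$ points of height at most $B$. This is a contradiction.
\end{proof}

\end{document}
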